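\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{tm}{Theorem}
\newtheorem*{tm*}{Theorem}
\newtheorem{cl}{Corollary}
\theoremstyle{definition}
\newtheorem{df}{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\chr}{char}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
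\newcommand{\bE}{\mathbf E}
\newcommand{\bB}{\mathbf B}
\newcommand{\bF}{\mathbf F}
\newcommand{\bP}{\mathbf P}

\begin{document}

\title[The order of the generic element of $\SK_1$]{The order of the generic element of the reduced Whitehead group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a central simple algebra over an arbitrary field $F$ and let $G=\SL_1(A)$. The reduced Whitehead group of $A$ over the function field $F(G)$ is computed. It is the direct sum of $\SK_1(A)$ and the cyclic group generated by the generic element, and the order of this element is the index of $A$ divided by the product of its prime factors. The torsion order of $G$ is shown to be the same number.
\end{abstract}

\maketitle

\section*{Introduction}

The reduced Whitehead group $\SK_1(A)$ of a central simple $F$-algebra $A$ is the kernel of the reduced norm $K_1(A)\to F^\times$. S.\,Wang \cite{wang} proved that it vanishes if the index of $A$ is square-free, and also if $F$ is a number field. By a transfer argument, the first statement implies that for every field $L/F$ the group $\SK_1(A_L)$ is killed by
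$$
\nu(A)=\ind A\,\Big/\prod_{p\,\mid\,\ind A}p ,
$$
where $p$ runs through primes. V.\,Platonov \cite{plat} found the first nontrivial examples. The exponent $\nu(A)$ is attained by certain totally ramified algebras over fields of iterated Laurent series (see \cite[Ch.~11]{tw}). For an arbitrary algebra, A.\,Suslin \cite{sus} conjectured that the generic element $\xi\in\SK_1(A_{F(G)})$, where $G=\SL_1(A)$, is nonzero whenever $\nu(A)>1$. A.\,Merkurjev \cite{mer93,mer06} proved this for index divisible by $4$, and recently S.\,Baek and A.\,Merkurjev \cite{bm} proved the whole conjecture. Their argument passes to index $p^2$, where $\SK_1$ is killed by $p$. So it shows that the order of $\xi$ is divisible by each prime dividing $\nu(A)$, which determines the order only for cube-free index. B.\,Kahn \cite[\S10]{kahn} studied the quotient $\SK_1(A_{F(G)})/\SK_1(A)$, computed it for index $4$ and conjectured that it is always cyclic.

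We compute this quotient for all algebras over all fields. The computation compares $K_1$ with coefficients in $A$ on the varieties $\SL_1(A)$ and $\GL_1(A)$. As in I.\,Panin's splitting principle \cite{pan}, the comparison is made over a splitting variety, here the Severi--Brauer variety $X$ of $A$. Its main ingredient is that, locally at $p$, every cycle of positive dimension on $X$ is equivalent to a cycle swept out by linear subspaces of dimension between $1$ and $p-1$. On the varieties of such subspaces the index of $A$ is at most $p$. For this reason the passage to $X$ costs a single factor $p$, however large the index is.

\begin{tm*}
Let $A$ be a central simple algebra over a field $F$ and let $G=\SL_1(A)$. The generic element $\xi$ has order exactly $\nu(A)$, and
$$
\SK_1(A_{F(G)})=\SK_1(A)\oplus\bigl(\Z/\nu(A)\bigr)\cdot\xi .
$$
\end{tm*}

Thus Wang's bound is sharp for every algebra. For example, if $A$ has index $p^r>1$ over a number field, then $\SK_1(A_{F(G)})\simeq\Z/p^{r-1}$. Moreover, $\nu(A)$ is the least positive integer that universally kills the zero-cycles of degree zero on a smooth compactification of $G$.

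We do not use the main theorem of \cite{bm}, but one step of the proof uses a construction from \cite[\S3]{bm}: a subvariety of $X$ is projected to a hypersurface and compared with a Chern class of a sheaf of $A$-modules. There it is applied to cycles of dimension at most $p-2$. Here it is combined with an induction on the index, which covers all dimensions.

Section 1 defines the generic element and fixes notation. Section 2 provides the projections, including over imperfect fields, and Section 3 uses them to describe cycles on $X$. In Section 4 this description is turned into a lifting statement for $K_1$. In Section 5 we extend classes from $\SL_1(A)$ to $\GL_1(A)$, and in Section 6 we deduce the theorem.

\section{Construction of the generic element}

\subsection{K-theory with coefficients in $A$}

Let $A$ have degree $n\geqslant2$. Varieties are integral, and modules are right modules. For a scheme $T$ over $F$, let $K_*(T,A)$ be the K-theory of coherent $\cO_T\otimes_FA$-modules. On regular schemes it is contravariant. We use localization, d\'evissage, homotopy invariance for affine bundles and the fundamental theorem \cite[\S\S5--7]{quil} without further mention.

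The \emph{reduced dimension} of an $A_L$-module $M$ is $(\dim_LM)/n$. It identifies $K_0(A_L)$ with $\ind(A_L)\Z\subset\Z$. If $v$ is a discrete valuation of $L$, trivial on $F$, with residue field $\kappa$, then the boundary map $K_1(A_L)\to K_0(A_\kappa)\subset\Z$ is $v\circ\Nrd$.

\begin{df}
Let $T$ be a smooth variety. An element of $K_1(T,A)$ is \emph{generically trivial} if its image in $K_1(A_{F(T)})$ is zero.
\end{df}

\begin{lm}\label{spec}
A generically trivial element of $K_1(T,A)$ has zero image in $K_1(A_{F(t)})$ for every point $t\in T$.
\end{lm}

\begin{proof}
Let $O\supset F$ be a discrete valuation ring with uniformizer $a$, fraction field $L$ and residue field $\kappa$. For $z\in K_1(A\otimes O)$ the boundary map $K_2(A_L)\to K_1(A_\kappa)$ takes $\{a\}\cdot z_L$ to $\pm z_\kappa$. So $z_L=0$ implies $z_\kappa=0$. Apply this along a regular system of parameters at $t$.
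\end{proof}

\subsection{Construction}

Let $H=\GL_1(A)$. It is the complement of the irreducible hypersurface $\Nrd=0$ in the affine space of $A$. Left multiplication by the tautological element is an automorphism of $\cO_H\otimes A$. As in \cite{lev,pan}, it defines a class $\tilde u\in K_1(H,A)$. Let $u\in K_1(G,A)$ be its restriction to $G=\SL_1(A)$. The \emph{generic element} $\xi\in\SK_1(A_{F(G)})$ is the image of $u$ at the generic point. We write K-groups additively.

\subsection{Notation}\label{notation}

\begin{itemize}
\item $d=n^2-1$ is the dimension of $G$.
\item $Y_l$ is the variety of right ideals of $A$ of reduced dimension $l$ (empty if $l>n$). $X=Y_1$ is the Severi--Brauer variety, of dimension $n-1$.
\item $I_l\subset X\times Y_l$ is the incidence variety. The projection $q\colon I_l\to Y_l$ is a Severi--Brauer scheme of relative dimension $l-1$.
\item $\cI$ is the tautological sheaf of right ideals on $X$. If $A=\End(V)$, then $X=\PP(V)$ and $\cI=\cO(-1)\otimes V^*$.
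\item $\pi\colon K_*(T\times X)\to K_*(T,A)$ is induced by $\cF\mapsto R\mathrm{pr}_{T*}(\cF\otimes\cI)$. It commutes with pull-backs between regular schemes $T$.
\item $\cM_i(T)$ and $\cM_i(T,A)$ are the categories of coherent sheaves and of coherent $\cO_T\otimes A$-modules with support of dimension at most $i$.
\item $Z_i(T)$ is the group of cycles of dimension $i$ on $T$.
\end{itemize}

\section{Projections to hypersurfaces}

In this section $L$ is a field containing an infinite perfect subfield, and $T$ is a smooth projective variety over $L$.

\subsection{Tame subvarieties}

For $x\in T$ put $\delta(x)=\dim_{L(x)}\Omega_{L(x)/L}$.

\begin{df}
A closed subvariety $Z\subset T$ of dimension $k$ is \emph{tame} if $\delta(z)\leqslant k$ for all $z\in Z$.
\end{df}

Over a perfect field every subvariety is tame, so this notion matters only for the $p$-part of the theorem in characteristic $p$. It is a variant of the condition in \cite[Remark~3.9]{bm}, where an argument for that characteristic is outlined. We need two elementary facts.

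(T1) \emph{If $x$ lies in the image of a smooth $L$-scheme of dimension at most $k$, then $\delta(x)\leqslant k$.} Indeed, $\delta\leqslant k$ on that scheme. Moreover, $\dim\Omega_{-/L}$ does not decrease in a finitely generated field extension, because adjoining one element adds one generator and at most one relation.

(T2) \emph{A tame subvariety of dimension $k$ is covered by finitely many smooth locally closed subvarieties of $T$ of dimension at most $k$.} Indeed, the maximal ideal of $\cO_{T,z}$ contains $\dim T-\delta(z)$ functions with independent differentials at $z$. Near $z$ they define a smooth subvariety of dimension $\delta(z)$, which contains an open part of the closure of $z$. Now use noetherian induction.

In particular, the components of a tame subvariety after an extension of $L$ are tame. The next proof follows the pattern of Chow's moving lemma, carried out over a perfect subfield.

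\begin{lm}\label{move}
The group $\CH_k(T)$ is generated by the classes of tame subvarieties.
\end{lm}

\begin{proof}
Let $Z\subset T$ be a closed subvariety of dimension $k$. We may assume that $k<\dim T$ and that $L$ is finitely generated over an infinite perfect field $k_0$. Let $B(Z)$ be the closure of the set of $z\in Z$ with $\delta(z)>k$. We use noetherian induction on $B(Z)$, and suppose that it is not empty.

Choose a smooth morphism $\cT\to\cV$ of smooth quasi-projective $k_0$-varieties with $k_0(\cV)=L$ and generic fiber $T$. Let $\overline\cT$ be a projective closure of $\cT$, of dimension $M$, and let $\cZ$ be the closure of $Z$ in $\overline\cT$. Partition $\cZ$ into finitely many smooth $k_0$-varieties $\Sigma$. Fix a closed point $b\in\cT$ in the closure of $B(Z)$.

Take a very ample line bundle on $\overline\cT$ whose sections separate $1$-jets at any two geometric points. Then $M+1$ general sections define a finite morphism $f\colon\overline\cT\to\PP^M_{k_0}$ with the following properties.

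(a) The morphism $f$ is \'etale at $b$. A geometric point $\bar b$ over $b$ is the only geometric point of $\cZ$ with image $f(\bar b)$.

(b) For each $\Sigma$, consider the scheme
$$
Q_\Sigma=\{(x,z)\in\cT\times\Sigma:\ x\ne z,\ f(x)=f(z)\},
$$
mapped to $\cV$ through $x$. Its generic fiber is smooth over $L$ of dimension at most $k$.

The first part of (a) is a nonempty open condition. The second holds because $f(z)=f(\bar b)$ imposes $M$ conditions on the sections, while $\dim\cZ<M$. For (b), the scheme $\cT\times\Sigma$ is smooth over $\cV$ of relative dimension $e=\dim T+\dim\Sigma$, and $e-M=\dim\Sigma-\dim\cV\leqslant k$. At a point off the diagonal the equation $f(x)=f(z)$ imposes $M$ conditions on the sections. If $e<M$, then $\dim Q_\Sigma<\dim\cV$ and the generic fiber is empty. If $e\geqslant M$, the relative differential of these $M$ equations is an arbitrary $M\times e$ matrix, and a drop of its rank imposes $e-M+1$ further conditions. So the locus of $Q_\Sigma$ where the rank drops has dimension less than $\dim\cV$ and misses the generic fiber. This proves (b).

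The restriction of $f$ to $\cT$ is flat, being a quasi-finite morphism of smooth varieties of the same dimension. By (a), the map $\cZ\to f(\cZ)$ is an isomorphism near $f(b)$, and $f^{-1}(f(\cZ))=\cZ$ near $b$ as schemes. Hence on $\cT$ we have $f^*[f(\cZ)]=[\cZ\cap\cT]+\cZ'$, where the support of the cycle $\cZ'$ does not contain $b$.

Restrict this equality to $T$. Its left side is rationally equivalent to a multiple of a power of a very ample class. By Bertini's theorem it is therefore equivalent to a combination of smooth, hence tame, subvarieties. Let $Z'$ be a component of $\cZ'|_T$. Each point of $Z'\setminus Z$ is in the image of the generic fiber of some $Q_\Sigma$. By (b) and (T1) we get $B(Z')\subset B(Z)\cap Z'$. This is a proper subset of $B(Z)$, since $b$ is not in the closure of $Z'$. The induction hypothesis applies to each $Z'$, and the lemma follows.
\end{proof}

\subsection{Choice of a projection}

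The following lemma refines \cite[Lemma~3.8]{bm} by also bounding inseparable degrees.

\begin{lm}\label{proj}
Let $Z\subset T$ be a tame subvariety of dimension $k$. There is a finite morphism $\psi\colon Z\to\PP^{k+1}_L$, birational onto its image, such that $[L(z):L(\psi(z))]\leqslant k+1$ for all $z\in Z$.
\end{lm}

\begin{proof}
Cover $Z$ by smooth subvarieties $U_j$ as in (T2), and put $c=\max(2,\chr L)$. Take a very ample line bundle on $T$ whose sections restrict surjectively to all geometric subschemes of length at most $c(k+1)$. Then $k+2$ general sections have no common zero on $Z$ and define a finite morphism $\psi$. Call a finite subscheme \emph{collapsed} if the restrictions of these sections to it span a space of dimension at most one.

The local complete intersection (l.c.i.) subschemes of length $\ell$ form an open subscheme of the Hilbert scheme of $U_j$. Its tangent spaces are the spaces of sections of the normal bundles, so its dimension is at most $\ell k$. For $\ell\leqslant c(k+1)$, being collapsed imposes $(\ell-1)(k+1)$ conditions on the sections. So the collapsed l.c.i.\ subschemes of such a length $\ell$ form a family of dimension at most
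\begin{equation}\label{count}
\ell k-(\ell-1)(k+1)=k+1-\ell .
\end{equation}

Let $z\in Z\cap U_j$ and $s=\psi(z)$, and let $\Omega$ be an algebraic closure of $L(s)$. Then $\zeta=\Spec(L(z)\otimes_{L(s)}\Omega)$ is a closed subscheme of $(U_j)_\Omega$ of length $[L(z):L(s)]$. It is mapped to a reduced point, so all its subschemes are collapsed.

Let $\kappa_0$ be the separable closure of $L(s)$ in $L(z)$, and choose a tower $\kappa_0\subset\kappa_1\subset\dots\subset L(z)$ with steps of prime degree. The components of $\zeta$ correspond to the $L(s)$-embeddings $\kappa_0\to\Omega$. Each component is filtered by the l.c.i.\ schemes $\Spec(L(z)\otimes_{\kappa_i}\Omega)$. Building up the components one after another, we get a chain of l.c.i.\ subschemes from a point to $\zeta$ in which each step multiplies the length by at most $c$. If $\zeta$ had length greater than $k+1$, some member of the chain would have length between $k+2$ and $c(k+1)$. This contradicts (\ref{count}).

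Finally, let $z$ be the generic point of $Z$. If $L(z)\ne L(s)$, then $\zeta$ contains a subscheme of length $2$. Its support lies over $z$, so it gives a point of the Hilbert scheme of transcendence degree at least $k$. This contradicts (\ref{count}) for $\ell=2$.
\end{proof}

\section{Cycles on Severi--Brauer varieties}

In this section $\ind A$ is a power of a prime $p$, and cycles have coefficients in $\Z_{(p)}$.

\subsection{Ruled cycles}

Let $S$ be a scheme of finite type over a field containing $F$. Flat pull-back to $S\times I_l$ followed by push-forward defines
$$
\rho_l\colon Z_{i-l+1}(S\times Y_l)\to Z_i(S\times X).
$$

\begin{df}
A cycle on $S\times X$ is \emph{ruled} if it has the form $\sum_{l=2}^p\rho_l(\alpha_l)$. A \emph{vertical divisor} in $Z_i(S\times X)$ is the divisor of a function on a subvariety of dimension $i+1$ whose image in $S$ has dimension at most $i$.
\end{df}

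The maps $\rho_l$ commute with proper push-forward in $S$ \cite[Prop.~1.7]{ful}, so such push-forwards preserve ruled cycles. Call a field $L/F$ \emph{good} if every cycle of positive dimension on $X_L$ is rationally equivalent to a ruled cycle.

\begin{lm}\label{spread}
Suppose that the residue fields of all points of $S$ are good. Then every cycle in the kernel of $Z_i(S\times X)\to Z_i(S)$ is the sum of a ruled cycle and a combination of vertical divisors.
\end{lm}

\begin{proof}
Let $\gamma$ be such a cycle, and let $j\leqslant i$ be the largest dimension of the image in $S$ of a component of $\gamma$. For each point $s\in S$ of dimension $j$, the components with generic point over $s$ define a cycle $\gamma_s$ of dimension $i-j$ on the fiber $X_{\kappa(s)}$.

If $j=i$, then $\gamma_s$ has degree zero. It is rationally equivalent to zero, because the degree map on $\CH_0$ of a Severi--Brauer variety over any field is injective (Panin's theorem, see \cite[Cor.~7.3]{cm}). If $j<i$, then $\gamma_s$ is rationally equivalent to a ruled cycle by assumption.

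Take the closures of the subvarieties that occur in these relations. The functions then give vertical divisors. Subtracting the resulting cycles from $\gamma$ decreases $j$, and we conclude by induction.
\end{proof}

\subsection{Generation by ruled cycles}

\begin{prop}\label{ruled}
Every field $L/F$ is good. Consequently, the conclusion of Lemma~\ref{spread} holds for every $S$.
\end{prop}

\begin{proof}
We use induction on $m=\ind A_L$. Extensions of degree prime to $p$ preserve $m$, and relations descend along them by push-forward. So we may assume that all finite extensions of $L$ have $p$-power degree. Then $L$ contains an infinite perfect field, and Section 2 applies.

Write $A_L=\End_D(D^b)$, where $D$ is a division algebra of degree $m$. Then $(Y_l)_L$ is the variety of $D$-submodules of $D^b$ of reduced dimension $l$. Let $X^{(a)}\subset X_L$ consist of the submodules contained in $D^a$, so that $X^{(b)}=X_L$. Fix $k\geqslant1$. We call a class in $\CH_k(X_L)$ ruled if it contains a ruled cycle.

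\smallskip
\emph{Step 1: reduction to cycles on $X^{(1)}$.}
For $a\geqslant2$, projection to the last coordinate makes $X^{(a)}\setminus X^{(a-1)}$ a vector bundle over $X^{(1)}$. Its fiber over an ideal $J$ is $\Hom_D(J,D^{a-1})\neq0$. So $\CH_k(X^{(a)})$ is generated by cycles on $X^{(a-1)}$ and by the closures $\widetilde Z$ of the preimages of subvarieties $Z\subset X^{(1)}$.

Let $W$ be the projectivization of this bundle over $Z$. It maps to $(Y_2)_L$ by $(J,[\varphi])\mapsto\varphi(J)\oplus J$. The corresponding family of lines consists of the closures of the lines through the origins of the fibers, so it maps birationally onto $\widetilde Z$. Hence $[\widetilde Z]$ is the image under $\rho_2$ of the push-forward of $[W]$.

It remains to treat cycles on $X_D:=X^{(1)}$, which has dimension $m-1$. In particular, the case $m=1$ is finished. Let $m>1$, let $\cI_D$ be the tautological sheaf on $X_D$, and put $\cE=\mathcal Hom_D(\cI_D,\cO\otimes D)$. Over a splitting field, $\cE\simeq\cO(1)^{\oplus m}$.

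\smallskip
\emph{Step 2: a class $\theta\in\CH_k(X_D)$ that is a polynomial in the Chern classes of $\cE$ is ruled.}
The absolute Galois group of $L$ is a pro-$p$-group. So a separable maximal subfield of $D$ contains a cyclic extension $E/L$ of degree $p$, and $\ind D_E=m/p$. Over a separable closure $D=\End(V)$ and $V=\bigoplus_\tau V_\tau$, where $\tau$ runs through the $p$ embeddings of $E$.

Let $U\subset X_D$ be the open set of lines with nonzero projection to every $V_\tau$. Let $R\subset(Y_p)_L$ be the closed subvariety of sums $\bigoplus_\tau\ell_\tau$ of lines $\ell_\tau\subset V_\tau$. Both are defined over $L$. The map $q^{-1}(R)\to X_D$ is an isomorphism over $U$. Its inverse gives a flat morphism $g\colon U\to R$, $J\mapsto EJ$, and $\rho_p(\alpha)|_U=g^*\alpha$ for every cycle $\alpha$ on $R$.

Let $\mathcal J$ be the tautological sheaf of $(E,D)$-bimodules on $R$. On $U$, multiplication is an isomorphism $E\otimes_L\cI_D\simeq g^*\mathcal J$. Therefore
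$$
\cE|_U\simeq g^*\mathcal Hom_{(E,D)}(\mathcal J,\cO\otimes D).
$$
Hence $\theta|_U=g^*\alpha$ for some $\alpha$, and $\theta-\rho_p(\alpha)$ is represented by a cycle on $X_D\setminus U$.

If $x\in X_D$ and $E\otimes L(x)$ is a field, then the $p$ projections of the corresponding line are Galois conjugate, so $x\in U$. Thus $E$ embeds in the residue field of every point outside $U$. So $\theta-\rho_p(\alpha)$ is a push-forward from $X_E$, and it is ruled by the induction hypothesis.

\smallskip
\emph{Step 3: the class of any subvariety $Z\subset X_D$ of dimension $k$ is ruled.}
For $k=m-1$ this is Step 2 with $\theta=1$. Let $k\leqslant m-2$. By Lemma~\ref{move} we may assume that $Z$ is tame. Take $\psi\colon Z\to P=\PP^{k+1}_L$ as in Lemma~\ref{proj}, and put $S=\psi(Z)$. For every $s\in S$ the algebra $D_{L(s)}$ is split by an extension of degree at most $k+1<m$. So $L(s)$ is good by the induction hypothesis, and Lemma~\ref{spread} applies to $S$.

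We now use the Chern class construction of \cite[Lemma~3.10 and Prop.~3.12]{bm}, slightly modified. Let $\cF=\psi_*(\cI_D|_Z)$ and $\kappa=[\cO_P\otimes D]+[\cF]\in K_0(P,D)$. Pull $\kappa$ back to $P\times X_D$ and apply the exact functor $\mathcal Hom_D(\cI_D,-)$. This gives a class $\varepsilon\in K_0(P\times X_D)$ of rank $m$, and $c_m(\varepsilon)\in\CH_k(P\times X_D)$.

Over $P\setminus S$ the class $\varepsilon$ is the pull-back of $[\cE]$, and $c_m(\cE)=0$ because $\dim X_D<m$. So $c_m(\varepsilon)$ is represented by a cycle $\gamma$ on $S\times X_D$.

Over a splitting field $\varepsilon=\kappa'\boxtimes[\cO(1)]$. Here $\kappa'=m+[\cF']$, and the sheaf $\cF'$, which corresponds to $\cF$ under Morita equivalence, is generically a line bundle on $S$. With $h=c_1(\cO(1))$ we get
$$
c_m(\varepsilon)=\sum_{i=0}^mc_i(\kappa')\,h^{m-i}.
$$
The push-forward of this class to $P$ is $c_1(\kappa')=[S]$. The group $Z_k(S)$ is generated by $[S]$ and embeds in the Chow group of $P$ over the splitting field. So $\gamma$ pushes forward to the cycle $[S]$.

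The graph $\Gamma\subset S\times X_D$ of $\psi$ has the same push-forward. By Lemma~\ref{spread}, the cycle $[\Gamma]-\gamma$ is rationally equivalent on $S\times X_L$ to a ruled cycle. Pushing forward to $X_L$, we see that $[Z]-\mathrm{pr}_{X_D*}c_m(\varepsilon)$ is ruled.

By the syzygy theorem for $D[x_0,\dots,x_{k+1}]$, the group $K_0(P,D)$ is generated by the classes of $\cO_P(j)\otimes D$. So $\varepsilon$ is an integral combination of the classes $[\cO_P(j)\boxtimes\cE]$, and $\mathrm{pr}_{X_D*}c_m(\varepsilon)$ is a polynomial in the Chern classes of $\cE$. It is ruled by Step 2, and hence so is $[Z]$.
\end{proof}

\section{Lifting of generically trivial elements}

\subsection{Vanishing lemmas}

In this subsection and the next one the index of $A$ is arbitrary. The images considered in the following two lemmas are connective K-groups in the sense of S.\,Cai \cite{cai}.

\begin{lm}\label{split}
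Let $T$ be a variety such that $A$ splits over all its residue fields. For $j<d$ the map $K_0(\cM_j(G\times T))\to K_0(\cM_{j+1}(G\times T))$ is zero.
\end{lm}

\begin{proof}
The variety $\SL_n$ is a retract of $\GL_n$, which is open in an affine space. So $\CH_i(\SL_n)=0$ for $i<d$. All fibers of $G\times T\to T$ are isomorphic to $\SL_n$. By induction on the dimension of the image of a cycle in $T$, we get $\CH_i(G\times T)=0$ for $i<d$.

Thus the $j$-cycle of an element of $K_0(\cM_j)$ is a sum of divisors of functions. By localization, modulo the kernel of the map to $K_0(\cM_{j+1})$ this element comes from $K_0(\cM_{j-1})$. We conclude by induction on $j$.
\end{proof}

\begin{lm}\label{kill}
For $j<d$ the image of the map
$$
K_0(\cM_j(G\times Y_l))\to K_0(\cM_{j+1}(G\times Y_l))
$$
is killed by $l$.
\end{lm}

\begin{proof}
The source is generated by the classes $[\cO_W]$ of subvarieties $W$ of dimension at most $j$. Let $W'\subset G\times I_l$ be the preimage of $W$, and put
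$$
\lambda=\sum_{i=0}^{l-1}(-1)^i[\Omega^i_{W'/W}].
$$
Up to sign this is $\gamma^{l-1}([\Omega^1_{W'/W}]-(l-1))$. Multiplication by the $r$-th term of the $\gamma$-filtration lowers the filtration by dimension of support by $r$ \cite[Exp.~X, 1.3]{sga}. So the class of $\lambda$ in the Grothendieck group of coherent sheaves on $W'$ is the image of some $\lambda'\in K_0(\cM_j(W'))$.

For a Severi--Brauer scheme $Rq_*\Omega^i_{W'/W}\simeq\cO_W[-i]$, so $q_*\lambda=l[\cO_W]$. Since $\cM_j(W)$ consists of all coherent sheaves on $W$, we have $q_*\lambda'=l[\cO_W]$ in $K_0(\cM_j(W))$. By Lemma~\ref{split} for $T=I_l$, the element $\lambda'$ vanishes in $K_0(\cM_{j+1}(G\times I_l))$. Pushing forward along $q$ gives the result.
\end{proof}

\subsection{Filtration by dimension of support}

Consider the K-theory spectra
$$
\bE_i=K(\cM_i(G\times X)),\qquad \bB_i=K(\cM_i(G,A)).
$$
By the theorem of the heart \cite{bar}, they are also the K-theory spectra of the stable $\infty$-categories of bounded complexes with cohomology in the respective categories $\cM_i$. So the functor defining $\pi$ gives maps $\bE_i\to\bB_i$, compatible as $i$ varies. Let $\bF_i$ be their homotopy fibers.

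We write $\gr_i$ for the cofiber of the map from the term $i-1$ to the term $i$. By localization and d\'evissage,
$$
\gr_i\bE=\bigoplus_xK(F(x)),\qquad\gr_i\bB=\bigoplus_gK(A_{F(g)}),
$$
where $x$ and $g$ run through the points of dimension $i$ of $G\times X$ and of $G$. The map $\pi$ kills the summand of $x$ if the image $g$ of $x$ has dimension less than $i$. Otherwise it is given by tensoring with $\cI(x)$ and restricting scalars to $F(g)$. On $\pi_0$ it is the push-forward of cycles, followed by no further identification than $K_0(A_{F(g)})\subset\Z$.

\begin{lm}\label{onto}
The map $\gr_i\bE\to\gr_i\bB$ is surjective on $\pi_0$ and $\pi_1$. Hence
$$
\pi_0\gr_i\bF=\ker\bigl(Z_i(G\times X)\to Z_i(G)\bigr),
$$
and $\pi_0\bE_i\to\pi_0\bB_i$ is surjective.
\end{lm}

\begin{proof}
Let $L=F(g)$, let $N$ be a simple $A_L$-module and let $D=\End_{A_L}(N)$. Then $K_0(A_L)$ is generated by $[N]$, and $K_1(A_L)$ is generated by the automorphisms $a\in D^\times$ of $N$. Choose a maximal subfield $E\subset D$ containing $a$. It makes $N$ an $A_E$-module of reduced dimension $1$. This gives a closed point $x\in X_L$ with residue field $E$ and $\cI(x)\simeq N$. So $[N]$ and $a$ come from $K_0(E)$ and $K_1(E)$.

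The formula follows from the exact sequence of homotopy groups. The last statement follows by induction on $i$.
\end{proof}

\subsection{Application}

Since $\dim(G\times X)=d+n-1$, the image of $\pi_1\bE_{d-1}$ in $K_1(G\times X)$ consists of the elements supported in codimension at least $n$.

\begin{prop}\label{lift}
Let $\ind A$ be a power of $p$, and let $z\in K_1(G,A)$ be generically trivial. Then there are an integer $a$ prime to $p$ and an element $y\in K_1(G\times X)$, supported in codimension at least $n$, such that $\pi(y)=ap\cdot z$.
\end{prop}

\begin{proof}
We localize all homotopy groups at $p$. Put
$$
\bP_i=\bigoplus_{l=2}^pK(\cM_{i-l+1}(G\times Y_l)).
$$
Pull-back to $G\times I_l$ followed by derived push-forward to $G\times X$ defines maps $\bP_i\to\bE_i$, which induce the $\rho_l$ on cycles.

The geometric fibers of $q\colon I_l\to Y_l$ are projective spaces of positive dimension, on which $\cI$ is a sum of copies of $\cO(-1)$. So $Rq_*\cI=0$. By the projection formula, the functors just defined take values in the full subcategory of complexes killed by $\pi$. Therefore they give maps $\rho\colon\bP_i\to\bF_i$, compatible as $i$ varies.

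\smallskip
\emph{Claim. The groups $\pi_0\bP_i$ and $\pi_0\bF_i$ have the same image in $\pi_0\bF_{i+1}$.}

We use induction on $i$, the case $i<0$ being trivial. Let $\varphi\in\pi_0\bF_i$. By Lemma~\ref{onto} and Proposition~\ref{ruled} for $S=G$, its image in $\pi_0\gr_i\bF$ is the sum of a ruled cycle and a combination of vertical divisors. The ruled cycle is the image of some $\alpha\in\pi_0\bP_i$.

The functions defining the vertical divisors form an element of $\pi_1\gr_{i+1}\bE$. Its image in $\pi_1\gr_{i+1}\bB$ is zero, so it lifts to $f\in\pi_1\gr_{i+1}\bF$. The boundary $\partial f\in\pi_0\bF_i$ vanishes in $\pi_0\bF_{i+1}$. Its cycle is the given combination of divisors \cite[\S7, Prop.~5.14]{quil}.

So $\varphi-\rho(\alpha)-\partial f$ vanishes in $\pi_0\gr_i\bF$ and comes from $\pi_0\bF_{i-1}$. By the induction hypothesis it comes from $\pi_0\bP_{i-1}$. The claim follows.

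\smallskip
Since $z$ is generically trivial, it is the image of some $z'\in\pi_1\bB_{d-1}$. Let $\omega\in\pi_0\bF_{d-1}$ be the image of $z'$ under the connecting map. It is the obstruction to lifting $z'$ to $\pi_1\bE_{d-1}$.

By Lemma~\ref{onto}, the image of $z'$ in $\pi_1\gr_{d-1}\bB$ does lift. So $\omega$ vanishes in $\pi_0\gr_{d-1}\bF$ and comes from $\pi_0\bF_{d-2}$. By the claim, $\omega$ lies in the image of the composition
$$
\pi_0\bP_{d-2}\to\pi_0\bP_{d-1}\to\pi_0\bF_{d-1}.
$$
Each $l\leqslant p$ divides $p$ in $\Z_{(p)}$. So by Lemma~\ref{kill} the image of the first map is killed by $p$. Hence $p\omega=0$, and $pz'$ lifts to $\pi_1\bE_{d-1}\otimes\Z_{(p)}$. It remains to clear denominators.
\end{proof}

\section{Extension from $\SL_1(A)$ to $\GL_1(A)$}

In this section the index of $A$ is arbitrary. Let $X'$ be the variety of idempotents $e\in A$ such that $eA$ has reduced dimension $1$. The map $X'\to X$, $e\mapsto eA$, is an affine bundle. For $t\in\Gm$ put $e(t)=te+1-e\in H$. Then $\Nrd e(t)=t$.

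\begin{lm}\label{extend}
Every $y\in K_1(G\times X)$ is the restriction of an element $\tilde y\in K_1(H\times X)$. If $y$ is supported in codimension at least $n$, then $\tilde y$ can be chosen so that $\pi(\tilde y)\in K_1(H,A)$ is generically trivial.
\end{lm}

\begin{proof}
The map $(h,e)\mapsto(h\cdot e(\Nrd h)^{-1},\,\Nrd h,\,e)$ is an isomorphism from $H\times X'$ to $G\times\Gm\times X'$. So the morphism
$$
r\colon H\times X'\to G\times X,\qquad(h,e)\mapsto(h\cdot e(\Nrd h)^{-1},\,eA)
$$
is flat. On $G\times X'$ it is the projection. By homotopy invariance, $r^*y$ is the pull-back of a unique $\tilde y\in K_1(H\times X)$, and $\tilde y$ restricts to $y$.

Suppose that $y$ is supported in codimension at least $n$, and let $L=F(H)$. By flatness, the image of $r^*y$ in $K_1(X'_L)$ is also supported in codimension at least $n$. The $j$-th quotient of the filtration of $K_1(X'_L)$ by codimension is a subquotient of the K-cohomology group $H^j(X'_L,\mathcal K_{j+1})$. K-cohomology is invariant under affine bundles \cite[Prop.~8.6]{rost}, so this group equals $H^j(X_L,\mathcal K_{j+1})$. It vanishes for $j\geqslant n$ because $\dim X=n-1$.

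Thus $r^*y$ vanishes on $X'_L$, and $\tilde y$ vanishes on $X_L$. So $\pi(\tilde y)$ vanishes in $K_1(A_L)$.
\end{proof}

\begin{prop}\label{divide}
Suppose that a generically trivial element $\tilde z\in K_1(H,A)$ restricts to $Nu$ on $G$, where $N\in\Z$. Then $\ind A$ divides $N$.
\end{prop}

\begin{proof}
The element $w=N\tilde u-\tilde z$ restricts to zero on $G$. Over an algebraic closure $\bar F$, Morita equivalence identifies $K_1(H_{\bar F},A)$ with $K_1(\GL_n)$. We have $\GL_n\simeq\SL_n\times\Gm$ as varieties, and $K_0(\SL_n)=\Z$ because $\SL_n$ is a retract of $\GL_n$. By the fundamental theorem, the kernel of the restriction $K_1(\GL_n)\to K_1(\SL_n)$ is $\Z\cdot[\det]$. The image of $w_{\bar F}$ in $\bar F(H)^\times$ is $\det^N$, so
$$
w_{\bar F}=N\cdot[\det].
$$

Consider the composition
$$
K_1(H,A)\to K_1(\Gm\times X',A)\to K_0(X',A)\simeq K_0(X,A)\to K_0(A).
$$
The first map is the pull-back along $(t,e)\mapsto e(t)$, the second is the boundary at $t=0$, and the last is the push-forward to $\Spec F$. These maps commute with extension of scalars and Morita equivalence. Over $\bar F$ they send $[\det]$ to $[t]$, then to $[\cO]$, and then to $1$. So the image of $w$ in $K_0(A)=\ind(A)\Z$ equals $N$.
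\end{proof}

\section{Computation of $\SK_1(A_{F(G)})$}

\subsection{The order of the generic element}

\begin{prop}\label{order}
The element $\xi$ has order $\nu(A)$.
\end{prop}

\begin{proof}
Let $p$ be a prime and let $p^r$ be the $p$-part of $\ind A$. Take a finite Galois splitting field of $A$ that contains a maximal subfield of the $p$-primary division component of $A$. Let $F'$ be the fixed field of a Sylow $p$-subgroup. Then $[F':F]$ is prime to $p$ and $\ind A_{F'}=p^r$. Over $F'$ the maximal subfield is a tower of extensions of degree $p$. So there is a field $E_p/F'$ of degree $p^{\max(r-1,0)}$ such that $\ind A_{E_p}$ divides $p$.

By Wang's theorem $\xi$ vanishes over $E_p(G)$, so $[E_p:F]\,\xi=0$. The $p$-parts of $[E_p:F]$ and $\nu(A)$ are equal. Since $p$ is arbitrary, $\nu(A)\xi=0$.

Conversely, let $N\xi=0$ and $r\geqslant1$. We work over $F'$. The element $Nu$ is generically trivial. By Proposition~\ref{lift} we have $apN\cdot u=\pi(y)$, where $a$ is prime to $p$ and $y$ is supported in codimension at least $n$. By Lemma~\ref{extend}, this is the restriction of the generically trivial element $\pi(\tilde y)$ on $H$. By Proposition~\ref{divide}, $p^r$ divides $apN$. So $p^{r-1}$ divides $N$.
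\end{proof}

\subsection{Generators}

\begin{prop}\label{gener}
The group $\SK_1(A_{F(G)})$ is generated by $\xi$ and the image of $\SK_1(A)$.
\end{prop}

\begin{proof}
Let $x\in\SK_1(A_{F(G)})$. The cycle of its boundary in $\pi_0\bB_{d-1}$ is the divisor of $\Nrd x=1$. So the boundary comes from $\pi_0\bB_{d-2}$, and by Lemma~\ref{onto} from $\pi_0\bE_{d-2}$. The map $\pi_0\bE_{d-2}\to\pi_0\bE_{d-1}$ is zero by Lemma~\ref{split}. Hence the boundary vanishes, and $x$ is the image of some $z\in K_1(G,A)$.

The map $\pi\colon K_1(G\times X)\to K_1(G,A)$ is surjective, since the functor $M\mapsto\mathcal Hom_A(\cI,\mathrm{pr}_G^*M)$ gives a section. By Lemma~\ref{extend}, $z$ extends to an element $\tilde z\in K_1(H,A)$.

The reduced norm of $\tilde z$ is an invertible function on $H$ equal to $1$ on $G$. So it is $\Nrd^j$ for some $j\in\Z$. Thus the image of $\tilde z-j\tilde u$ at the generic point lies in $\SK_1(A_{F(H)})$.

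For any field $L$ the map $\SK_1(A_L)\to\SK_1(A_{L(t)})$ is surjective (Platonov's stability theorem). Indeed, an element of the target has zero boundaries on the affine line, so it comes from $K_1(A_L[t])=K_1(A_L)$. Since $H$ is rational, there is $x_0\in\SK_1(A)$ such that $\tilde z-j\tilde u-x_0$ is generically trivial. Lemma~\ref{spec}, applied to the generic point of $G\subset H$, gives $x=j\xi+x_0$.
\end{proof}

\subsection{Final result}

\begin{tm}\label{main}
For every central simple algebra $A$ over a field $F$, the map
$$
\SK_1(A)\oplus\Z/\nu(A)\to\SK_1(A_{F(G)}),\qquad(x_0,j)\mapsto x_0+j\xi,
$$
is an isomorphism. The number $\nu(A)$ is the least positive integer that kills $\SK_1(A_L)$ for all fields $L/F$.
\end{tm}

\begin{proof}
The map is well defined by Proposition~\ref{order} and surjective by Proposition~\ref{gener}. If $x_0+j\xi=0$, then $x_0+ju$ is generically trivial on $G$. Lemma~\ref{spec} at the point $1\in G$ gives $x_0=0$, and then $\nu(A)$ divides $j$ by Proposition~\ref{order}.

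Every element of $\SK_1(A_L)$ is the value of $u$ at a point of $G(L)$. So it is killed by $\nu(A)$, again by Lemma~\ref{spec}. The field $L=F(G)$ shows that no smaller integer works.
\end{proof}

The \emph{torsion order} of a smooth projective variety $T$ with a rational point is the least positive integer that kills the degree zero part of $\CH_0(T_L)$ for all fields $L/F$.

\begin{cl}
Every smooth projective compactification $\overline G$ of $G=\SL_1(A)$ has torsion order $\nu(A)$.
\end{cl}

\begin{proof}
Since $\Nrd\xi=1$, the element $\xi$ of the cycle module $L\mapsto K_*(A_L)$ is unramified on $\overline G$. Pairing with it gives a homomorphism $\CH_0(\overline G_L)\to K_1(A_L)$ that sends a point of $G(L)$ to its class (see \cite{rost,mer08}). For $L=F(G)$ it sends the difference of the generic point and the identity to $\xi$. So any integer that kills this cycle is divisible by $\nu(A)$.

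Conversely, let $E_p$ be as in the proof of Proposition~\ref{order}. The set of $R$-equivalence classes in $G(L)$ is $\SK_1(A_L)$ \cite[\S18.2]{vos}, and it is trivial for all $L\supset E_p$. Zero-cycles on $\overline G_L$ can be moved into $G_L$, so the degree map on $\CH_0(\overline G_L)$ is injective for all such $L$. By transfer, the torsion order divides $[E_p:F]$ for every $p$. Hence it divides $\nu(A)$.
\end{proof}

\end{document}
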